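\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\F}{\mathbf F}
\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathscr O}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PsAut}{PsAut}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Hom}{Hom}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lem]{Remark}

\title[The effective cone conjecture for Frobenius split pairs]{The effective cone conjecture for Frobenius split rationally connected pairs}
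\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the effective cone conjecture for Frobenius split, separably rationally connected klt Calabi--Yau pairs, in every dimension and over every algebraically closed field of positive characteristic. That is, the pseudo-automorphism group acts on the effective cone with a rational polyhedral fundamental domain. It follows that such a pair has finitely many fibrations, and finitely many polarizations of each degree, up to symmetry. For threefolds in characteristic $p>5$ we deduce the Morrison--Kawamata--Totaro conjecture for the nef cone.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The cone conjecture of Morrison, Kawamata and Totaro predicts that the cones of divisors on a klt Calabi--Yau pair are rational polyhedral up to symmetry. For complex surfaces this is known by work of Sterk \cite{sterk}, Totaro \cite{totaro} and others. Lieblich and Maulik \cite{LM} proved it for K3 surfaces in odd characteristic, and pointed out how little was understood in higher dimension. In this paper we treat a class of pairs of arbitrary dimension in arbitrary characteristic $p>0$. Suppose that $(X,\Delta)$ is a Frobenius split $\Q$-factorial klt Calabi--Yau pair and that the smooth locus of $X$ contains a very free rational curve. We show that the pseudo-automorphisms of the pair act on $\Eff(X)$ with a rational polyhedral fundamental domain (Theorem \ref{T:main}).

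This form of the conjecture is due to Gachet, Lin, Stenger and Wang \cite{GLSW}. They show that in characteristic $0$ it is equivalent to the movable cone conjecture, granted good minimal models. Under the same assumption, Xu \cite{xu} has recently proved the cone conjecture for rationally connected complex pairs, and this is the result closest to ours. His proof rests on the minimal model program, on boundedness of Fano type fibrations, and on a finiteness theorem of Serebrennikov \cite{serebrennikov}. In characteristic $p$, the earlier general results we know of concern surfaces \cite{LM,BMS} and abelian varieties \cite{PS}. Our proof uses no Torelli theorem, lifting, minimal model program or resolution of singularities.

Call a big divisor \emph{minimal} if subtracting any prime divisor destroys bigness. By a criterion of Looijenga \cite{looijenga}, it is enough to show that the minimal divisors form finitely many orbits. We divide the problem according to two invariants of a divisor at a generic point: its Seshadri constant $\eps$ and its largest order of vanishing $w$. If $\eps$ is bounded below and $w$ is large, the divisor determines a fibration compatible with the splitting. The anticanonical class of the base can then be subtracted, so the divisor is not minimal. If $\eps$ is bounded below and $w$ is bounded, we obtain a model of bounded degree over a finite field, and there are finitely many of those. Finally, we show that $\eps$ cannot be small. Over $\mathbf C$ this last point is a theorem of Birkar \cite{birkar}.

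Several of the ideas have older relatives. In characteristic $0$, the link between small Seshadri constants and fibrations is developed in \cite{EKL,HK,AI}. We replace the differentiation used there by the Frobenius trace, whose effect on jets was studied in \cite{MS}. Proposition \ref{P:extend} plays the part of Viehweg's weak positivity theorem, for which Frobenius methods go back to \cite{patakfalvi}. Valuations were studied in connection with splittings in \cite{DS,canton}.

The paper is arranged as follows. Section \ref{S:jets} fixes notation, and section \ref{S:val} proves a uniform Izumi inequality. In sections \ref{S:fib} and \ref{S:extend} we construct the fibrations and extend sections from their fibers. Section \ref{S:bounded} treats divisors of bounded width, and section \ref{S:main} proves the main theorem and its consequence for the nef cone.

\section{Some results on splittings and jets}\label{S:jets}

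Fix a power $q$ of $p$. The letter $Q$ always denotes a power of $q$. Let $K$ be a function field of dimension $n$ over a perfect field $k$. A \emph{splitting} of $K$ is an additive map $\varphi:K\to K$ with $\varphi(a^qb)=a\varphi(b)$ and $\varphi(1)=1$. Write $\varphi_Q=\varphi^e$ if $Q=q^e$.

We use the following standard facts \cite{BK,SS}. The pairing $\varphi_Q(ab)$ is perfect. Thus, if $(u_\alpha)$ is a basis of $K$ over $K^Q$ and $u=\sum a_\alpha^Qu_\alpha$, then
\begin{equation}\label{E:gram}
(a_\alpha)=\big(\varphi_Q(u_\alpha u_\beta)\big)^{-1}\big(\varphi_Q(uu_\beta)\big).
\end{equation}
By duality $\varphi$ is a rational section of $\omega^{1-q}$. We write $(q-1)\Delta$ for its divisor on a normal model $X$. These pairs $(X,\Delta)$ are all crepant to one another. A divisorial valuation $v$ has coefficient at least $0$ in $\Delta$ exactly when $\varphi(\OO_v)\subset\OO_v$. It has coefficient at least $1$ exactly when
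\begin{equation}\label{E:invariant}
q\,v(\varphi(u))\geq v(u)\quad\text{for all }u\in K.
\end{equation}
A Krull valuation of $K/k$ satisfying \eqref{E:invariant} will be called \emph{invariant}. We say $\varphi$ is \emph{klt} if no divisorial valuation is invariant. A \emph{Frobenius split Calabi--Yau pair} is a projective pair $(X,\Delta)$ with $\Delta\geq0$ that arises in this way, for some $q$. Equivalently, $K_X+\Delta\sim_\Q0$ and the pair is globally sharply $F$-split.

Now let $k$ be algebraically closed and let $X$ be a normal projective model. We do not assume $\Delta\geq0$ unless we say so. Fix an integral divisor $P\geq0$ with $P+\Delta\geq0$, and take $P=0$ if $\Delta\geq0$. For a Weil divisor $D$ put $V(D)=H^0(X,\OO(D))\subset K$. Then
\begin{equation}\label{E:trace}
\varphi_Q(V(QD))\subset V(D+P).
\end{equation}

Fix an algebraically closed field $\Omega$ of infinite transcendence degree over $k$. A \emph{generic point} is a point $x\in X(\Omega)$ lying over the generic point of $X$. We extend $\varphi$ to $X_\Omega$. It preserves $\OO_x$, and for an ideal $I$ generated by at most $n$ elements we have
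\begin{equation}\label{E:order}
\varphi_Q(I^{[Q]})\subset I,\qquad\varphi_Q(I^{Q(N+n)})\subset I^N.
\end{equation}
If $s\notin\m_x^{[Q]}$, then $\varphi_Q(su)$ is a unit for some $u\in\OO_x$.

A subspace $H\subset K$ \emph{separates $t$-jets} if $H\otimes\Omega\to\OO_x/\m_x^{t+1}$ is onto. Under products of subspaces these orders add. Given a subfield $k\subsetneq M\subset K$, let $\eps_M(D)$ be the supremum of the ratios $t/j$ for which there are $\sigma\in K^\times$ and a subspace $H\subset M$, separating $t$-jets on a model of $M$, with $\sigma H\subset V(jD)$. Put
$$\eps(D)=\eps_K(D),\qquad w(D)=\sup\{\ord_x(s)/j:0\neq s\in V(jD)\otimes\Omega\}.$$
We call $w$ the \emph{width}. These functions are homogeneous and depend only on the $\Q$-linear equivalence class of $D$. They do not decrease when an effective divisor is added. Moreover, $\eps(D)>0$ exactly when $D$ is big.

Call a divisor $L$ \emph{prepared} if $L\geq P$ and $V(L)$ separates $nq$-jets and generates $K$.

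\begin{lem}\label{L:prepare}
Suppose $\eps(L-P)\geq\eps_0>0$. Then $aL$ is linearly equivalent to a prepared divisor, for some $a$ depending only on $n,q,\eps_0$. If $L$ is prepared and $m=4q^n+5$, there is a nonzero $c\in V(mL)$ such that $k[V(mL)][1/c]$ contains every $V(bL)$.
\end{lem}
\begin{proof}
Let $D=j(L-P)$, where $j\geq2$ and $j\eps_0>nq+n+2$. For large $Q$ the space $V(QD)$ separates $Q(nq+n+1)$-jets. Given $g\in\OO_x$, approximate $g^Q$ by an element of $V(QD)\otimes\Omega$ and apply $\varphi_Q$. By \eqref{E:trace} and \eqref{E:order}, $V(D+P)$ separates $nq$-jets. Replacing $L$ by a divisor equivalent to $jL$, we may assume that $L\geq P$ and that $V(L)$ separates $nq$-jets.

Then $V(L)$ contains a basis $(u_\alpha)$ of $K$ over $K^q$. Let $c=\det\varphi(u_\alpha u_\beta)\in V(2q^nL)$. If $u=\sum a_\alpha^qu_\alpha$ lies in $V(bL)$ and $b>m$, then \eqref{E:gram} gives $ca_\alpha\in V((b-1)L)$. The second claim follows by induction on $b$. It implies that $V(mL)$ generates $K$, which finishes the first.
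\end{proof}

Our finiteness statements will be proved by contradiction, using sequences. Fix a nonprincipal ultrafilter on the set of indices $i$. From now on divisors, subfields and so on may depend on $i$, which is omitted from the notation, and assertions are meant to hold for almost all $i$. Objects independent of $i$ are called \emph{fixed}; $X$ and $\varphi$ are always fixed. A positive quantity is \emph{bounded} if it is at most a fixed constant. Otherwise it tends to infinity along the ultrafilter, and we call it \emph{unbounded}.

\section{Invariant valuations}\label{S:val}

The following lemma is our substitute for a log resolution.

\begin{lem}\label{L:abhyankar}
Let $\psi$ be a klt splitting of a function field $K$ of dimension $r$ over a perfect field $\kappa$. Then every invariant Krull valuation is trivial.
\end{lem}
\begin{proof}
Let $v$ be invariant and nontrivial. Every nonzero $K^q$-linear form on $K$ is $\lambda(u)=\psi(au)^q$ for some $a\neq0$. The function $v(\lambda(u))-v(u)$ therefore attains its minimum $v(a)$ at $u_1=1/a$. It follows that $v(bu_1+u)=\min(v(bu_1),v(u))$ for $b\in K^q$ and $u\in\ker\lambda$. Extending forms by zero on $u_1$, we see that forms on $\ker\lambda$ also attain their minima. By induction, $K$ has a valuation-orthogonal basis over $K^q$. Hence $q^r$ is the product of the ramification index and the residue degree of $K/K^q$. These are at most $q^\rho$ and $q^\tau$, where $\rho$ is the rational rank of $v$ and $\tau$ is the transcendence degree of its residue field. Thus $\rho+\tau=r$, and $v$ is Abhyankar.

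Choose $a_1,\dots,a_\rho$ whose values are positive and form a basis of the value group. Choose units $b_1,\dots,b_\tau$ whose residues form a separating transcendence basis. The monomials in $a,b$ with exponents less than $q$ are an orthogonal basis of $K$ over $K^q$. The coefficient of the monomial $1$ gives a splitting $\psi_0$ for which $v$ is invariant. It corresponds to the form $(d\log a\wedge d\log b)^{1-q}$. Write $\psi=\psi_0(h\,\cdot)$. From $\psi_0(h)=\psi(1/h)=1$ we get $v(h)=0$.

By Knaf and Kuhlmann \cite[Theorem 1.1]{KK}, $v$ is centered at a smooth point of codimension $\rho$ on some model, with regular parameters $a'_1,\dots,a'_\rho$ in which the $a_l$, the $b_l$ and $h$ are monomials times units. The values of the $a_l'$ are again a basis, and $(a',b)$ are \'etale coordinates. So $h$ is a unit, and $d\log a\wedge d\log b=g\,d\log a'\wedge d\log b$ with $g$ regular. The preceding paragraph, applied to $(a',b)$, gives $v(hg^{1-q})=0$. Thus $g$ is a unit and the divisor $a_1'=0$ has coefficient $1$, a contradiction.
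\end{proof}

Consider a sequence of geometrically integral varieties $Z\subset\PP^b_\kappa$ over infinite perfect fields $\kappa$, with $b$ and $\deg Z$ bounded. It defines a variety $Z^*$ over the ultraproduct $\kappa^*$. For $u\in\kappa(Z)$, let $\deg u$ be the degree of its polar divisor on the normalization. The functions of bounded degree form the field $\kappa^*(Z^*)$. A sequence of splittings $\psi$ of $\kappa(Z)$ is \emph{bounded} if it preserves this field. In that case the zeros and poles of $\psi$ on the normalization have bounded degree.

\begin{prop}\label{P:izumi}
Suppose $\psi$ is bounded and klt. There is a constant $C$ with the following property. If $\delta>0$ and $v$ is a real valuation of $\kappa(Z)/\kappa$ with $v(\psi(u))\geq v(u)/q-\delta$ for all $u$, then
$$|v(u)|\leq C\delta\deg u\quad\text{for all }u\neq0.$$
\end{prop}
\begin{proof}
It suffices to treat an arbitrary sequence of triples $(v,\delta,u)$. The splitting of $\kappa^*(Z^*)$ is klt. Indeed, a smooth model with a divisor of coefficient at least $1$ is described by finitely many equations, and would exist for almost all $i$. The sequence $v$ gives a valuation of $\kappa^*(Z^*)$ with values in the ultrapower of $\R$ modulo the bounded multiples of $\delta$. It is invariant, hence trivial by Lemma \ref{L:abhyankar}. This proves the claim when $\deg u$ is bounded.

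Choose a finite separable linear projection $Z\to\PP^r$, with affine coordinates $y$. Let $u$ be a polynomial in $y$ of degree $a\geq1$, and take $a\leq Q<qa$. For some monomial $y^\alpha$ with exponents less than $Q$, the function $\psi_Q(uy^\alpha)$ is nonzero. It has bounded degree by \eqref{E:trace}, and its value is at least $v(uy^\alpha)/Q-2\delta$. Hence $v(u)\leq O(\delta a)$. The lower bound $v(u)\geq-O(\delta a)$ is clear.

An arbitrary $u$ satisfies a nontrivial equation $\sum c_lu^l=0$, where the $c_l$ are polynomials in $y$ of degree at most $\deg u$. Two nonzero terms have the same value, and the claim follows.
\end{proof}

\begin{cor}\label{C:finite}
Let $(X,\Delta)$ be a Frobenius split klt Calabi--Yau pair. The set $\mathscr E$ of divisorial valuations that are exceptional over $X$ and satisfy $\varphi(\OO_v)\subset\OO_v$ is finite.
\end{cor}
\begin{proof}
Take distinct $v_i\in\mathscr E$ with value group $\Z$. They satisfy the hypothesis of Proposition \ref{P:izumi} with $\delta=1$, so their limit $v$ is a $\Z$-valued valuation of $K$. It also satisfies $\varphi(\OO_v)\subset\OO_v$. By \eqref{E:gram}, $\OO_v$ lies in a finite $\OO_v^q$-module, hence is finite over $\OO_v^q$. So $v$ is trivial or divisorial (compare \cite{DS}).

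Choose a smooth affine model $U$ on which $v$ has a center, as follows. If $v$ is trivial, take $U\subset X$ disjoint from $\Delta$. Otherwise arrange that the center is a smooth principal divisor $G$ containing the support of the boundary on $U$. Almost all $v_i$ are centered on $U$ and are exceptional over it. The boundary on $U$ has smooth support and coefficient less than $1$, so these $v_i$ have negative coefficient. This is a contradiction.
\end{proof}

\section{Fibrations from divisors of large width}\label{S:fib}

Let $M=k(Y)$ be algebraically closed in $K$. Put $d=\dim Y$ and $r=n-d$, and let $M'$ be the perfect closure of $M$. A prime divisor of $X$ is \emph{vertical} if its valuation is nontrivial on $M$, and \emph{horizontal} otherwise. Let $Z$ be the reduced fiber through a generic point $x$. It is defined over $M'$ and has function field $KM'$.

We say that $L\geq0$ has \emph{bounded fibers} over $M$ if $V(L)$ generates $K$ over $M$ and
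$$\dim_{M'}M'V(mL)\leq Cm^r\quad\text{for all }m\geq1,$$
with $C$ fixed. Then $V(L)$ maps $Z$ birationally onto a variety of bounded degree, on which we measure degrees of functions. For a fixed $C'$ we have
\begin{equation}\label{E:degree}
\deg u\leq C'm\quad\text{for }u\in M'V(mL).
\end{equation}
Indeed, let $N_m$ be the free part of $V(mL)|_Z$ on a suitable normal model. Since $N_m\geq mN_1$, we get $m^{r-1}N_m\cdot N_1^{r-1}\leq N_m^r\leq r!\,Cm^r$.

\begin{prop}\label{P:fibration}
Suppose $L$ is prepared and $w(L)$ is unbounded. There is a field $M\neq k$, algebraically closed in $K$, with the following properties.
\begin{enumerate}
\item A subvariety $W$ through $x$ lies in $Z$ if and only if there is a fixed $T$ such that, for all $m$, every $s\in V(mL)\otimes\Omega$ with $\ord_xs>Tm$ vanishes on $W$.
\item $L$ has bounded fibers over $M$.
\item $\eps_M(L)$ is unbounded.
\item If $\Delta\geq0$, then $\varphi(M)\subset M$.
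\end{enumerate}
\end{prop}
\begin{proof}
Write $V_m=V(mL)$, and let $V_m(x,t)\subset V_m\otimes\Omega$ consist of the elements of order at least $t$ at $x$. Let $\Bs_t(x)$ be the union of the components through $x$ of the common zero set of $V_3(x,t)$.

\emph{Step 1: orders of vanishing propagate.} Suppose $x'$ is a generic point at which $V_3(x,t)$ vanishes. We claim that
\begin{equation}\label{E:propagate}
\ord_xs\leq(t+n)(\ord_{x'}s+m)\quad\text{for all }0\neq s\in V_m\otimes\Omega.
\end{equation}
Put $a=\lfloor Q/(\ord_{x'}s+m)\rfloor$. Then $s^a\in V_Q\otimes\Omega$ and $s^a\notin\m_{x'}^{[Q]}$. Since $V_Q$ separates $nQ$-jets, there is $u\in V_Q\otimes\Omega$ such that $\varphi_Q(s^au)\in V_3\otimes\Omega$ does not vanish at $x'$. Its order at $x$ is then less than $t$. By \eqref{E:order}, $a\ord_xs<Q(t+n)$. Now let $Q\to\infty$.

As $w(L)$ is unbounded, \eqref{E:propagate} shows that $V_3(x,t)\neq0$ for every fixed $t$.

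\emph{Step 2: the fibration.} Let $r<n$ be the largest dimension of $\Bs_t(x)$ for fixed $t$, attained at $t_0$. Fix $t\geq t_0$ and a component $W$ of $\Bs_t(x)$. Let $x'$ be generic on $W$ over $\overline{k(x)}$, and let $Z'$ be an $r$-dimensional component of $\Bs_{t_0}(x')$. Let $W^+$ be the smallest subvariety defined over $\overline{k(x)}$ that contains $Z'$. It contains $x'$, hence $W$. Applying \eqref{E:propagate} twice gives $W^+\subset\Bs_{t'}(x)$ for a fixed $t'$. By maximality of $r$ we get $W^+=Z'$.

First take $t=t_0$ and $\dim W=r$. Then $Z'=W$, so $Z'$ is unique. All generic points are conjugate, so $\Bs_{t_0}(x)$ has a unique $r$-dimensional component $Z_x$. Moreover $Z_{x'}=Z_x$ for $x'$ generic on $Z_x$. After composition with a power of Frobenius, $x\mapsto Z_x$ is thus a rational map to a Chow variety whose reduced fibers are the $Z_x$. Let $M$ be the algebraic closure in $K$ of the function field of its image.

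For arbitrary $W$, the variety $Z_{x'}=W^+$ is defined over $\overline{k(x)}$. So this map is constant on $W$, and $W\subset Z_x$. We conclude that
\begin{equation}\label{E:baselocus}
\Bs_t(x)=Z\quad\text{for every fixed }t\geq t_0.
\end{equation}
Together with \eqref{E:propagate}, this proves (1), with $T=t_0+n$ for $W=Z$.

\emph{Step 3: bounded multiplicity.} Choose \'etale coordinates $z_1,\dots,z_n\in V_1$ such that the first $r$ are coordinates on $Z$. Put $\zeta_l=z_l-z_l(x)$ and $\mathfrak z=(\zeta_1,\dots,\zeta_r)$. Fix $N\geq t_0$. By \eqref{E:baselocus}, the ideal $\mathfrak a$ generated by $\mathfrak z$ and $V_3(x,N)$ is $\m_x$-primary. If $V_{m_0}$ spans $\OO_x/\mathfrak a$, then $V_{3b+m_0}$ spans $\OO_x/\mathfrak a^b$ for all $b$. Here $m_0$ may be unbounded.

Take $Q\geq m_0$ and $b=(r+1)Q$, so that $\mathfrak a^b\subset\mathfrak z^{[Q]}+\m_x^{NQ}$. Approximating $Q$-th powers modulo $\mathfrak a^b$ and applying $\varphi_Q$, we find that $V_{m_1}$ spans $\OO_x/(\mathfrak z+\m_x^{N-n})$, where $m_1=3n+5$.

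Put $t_1=Tm_1+1$, and let $I$ be the ideal generated by $V_{m_1}(x,t_1)$. It is contained in the ideal $J$ of $Z$. The length of $\OO_x/(I+\mathfrak z+\m_x^{N-n})$ is at most $\ell=t_1^n$. Taking $N>n+\ell$ gives
\begin{equation}\label{E:multiplicity}
\m_x^\ell\subset I+\mathfrak z.
\end{equation}

\emph{Step 4: proof of (2).} Choose $f_1,\dots,f_d\in V_{m_1}(x,t_1)$ generating a reduction of $I$ modulo $\mathfrak z$. By \eqref{E:multiplicity}, they generate a parameter ideal of colength at most $\ell^d$ at the generic point of $Z$.

Let $u$ run through elements of $V_m$ that restrict to a basis of $V_m|_Z$. At the generic point of $Z$, the products $f^\alpha u$ with $|\alpha|\leq m$ are linearly independent modulo $(f)^{m+1}$. So every nonzero combination of them has order less than $\ell^d(m+1)$ along $Z$. They lie in $V_{(m_1+1)m}\otimes\Omega$, so by \eqref{E:propagate} such a combination has order $O(m)$ at $x$. Hence $\binom{m+d}{d}\dim V_m|_Z=O(m^n)$, which is (2).

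\emph{Step 5: the jets of $Z$ have bounded complexity.} Embed $K$ in $\Omega$ by means of $x$. In the ultrapower $\Omega^*$, let $\mathbf B$ be the field of quotients of elements of $V_m$ with $m$ bounded. It is algebraically closed in the ultrapower of $K$. Indeed, a root of a polynomial with coefficients in $V_m$, multiplied by the leading coefficient, lies in $V_{m'}$ with $m'$ bounded.

Let $\partial^\alpha s$ denote the Taylor coefficients of $s\in K$ in the variables $\zeta$. If $s=\sum a_\beta^Qz^\beta$ and $|\alpha|<Q$, then $\partial^\alpha s=\sum a_\beta^Q\partial^\alpha z^\beta$. So \eqref{E:gram} shows that for fixed $m$ and $\alpha$,
\begin{equation}\label{E:derivatives}
\sigma\,\partial^\alpha V_m\subset V_{m'}\quad\text{for some bounded }m'\text{ and some }0\neq\sigma\in V_{m'}.
\end{equation}

The truncations of $I$ and $J$ at all fixed orders define ideals $I^*\subset J^*$ of $\Omega^*[[\zeta]]$. By \eqref{E:derivatives}, each truncation of $I^*$ is defined over $\mathbf B$. The ideal $J^*$ is prime of dimension $r$, and $I^*$ has dimension at most $r$ by \eqref{E:multiplicity}. So $J^*$ is a minimal prime of $I^*$ and has finite orbit under $\Aut(\Omega^*/\mathbf B)$. Its truncations are therefore defined over the algebraic closure of $\mathbf B$.

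\emph{Step 6: proof of (3).} Choose $s_l\in V_{m_1}$ restricting to a basis of $V_{m_1}|_Z$. For $s\in V_{m_1}$ write $s=\sum g_l(s)s_l$ with $g_l(s)\in M'$. By \eqref{E:degree}, $V_{m_1}|_Z$ injects into $\OO_x/(J+\m_x^j)$ for a fixed $j$. Cramer's rule gives
$$g_l(s)=\sum_{|\alpha|<j}\beta_{l\alpha}\partial^\alpha s,$$
where the $\beta_{l\alpha}$ are independent of $s$, algebraic over $\mathbf B$, and purely inseparable over $K$. So $\beta_{l\alpha}^Q\in\mathbf B$ for a fixed $Q$. Put
$$h_l(s)=\sum_\alpha\beta_{l\alpha}^Q(\partial^\alpha s)^Q\in M'\cap K=M,\qquad\text{so that}\qquad s^Q=\sum_lh_l(s)s_l^Q.$$
Let $H\subset M$ be the span of all the $h_l(s)$. It contains $1$, and by \eqref{E:derivatives} we have $\sigma H\subset V_{m'}$ for some $\sigma\neq0$ and bounded $m'$.

Extend the $h_l$ semilinearly to $V_{m_1}\otimes\Omega$, and let $y\in Y(\Omega)$ be the image of $x$. If $s$ vanishes on $Z$, then $h_l(s)\in\m_y$. So $I^{[Q]}\subset\m_y\OO_x$, and \eqref{E:multiplicity} gives $\m_x^{\ell'}\subset\m_y\OO_x+\mathfrak z$ with $\ell'$ fixed.

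Fix a large $N$, and let $\mathfrak b\subset\OO_y$ be generated by the $h_l(s)$ with $s\in V_3(x,N)$. These generators have order at least $N-j$ at $x$. As $\OO_y\to\OO_x/\mathfrak z$ is faithfully flat, we get $\mathfrak b\subset\m_y^{N'}$ with $N'=\lfloor(N-j)/\ell'\rfloor$. On the other hand, $\mathfrak b\OO_x$ contains each $s^Q$, so $\mathfrak b$ is $\m_y$-primary by \eqref{E:baselocus}. If $H_0\subset M$ is a finite-dimensional space spanning $\OO_y/\mathfrak b$, then $H^bH_0$ spans $\OO_y/\mathfrak b^b$. Letting $b\to\infty$ gives $\eps_M(L)\geq N'/m'$. Since $N$ was arbitrary, (3) follows.

\emph{Step 7: proof of (4).} Now $P=0$. Say that $u\in K$ has \emph{precision} $N$ if
$$u\OO_y\subset V_2\otimes\Omega+\m_y^N\OO_x.$$
By (3), there are $\sigma H\subset V_j$ with $H\subset M$ separating $t$-jets and $N=\lfloor t/2j\rfloor$ unbounded. Take $Q$ large and $a=\lfloor Q/j\rfloor$. Choose $u\in V_Q$ with $\sigma_1=\varphi_Q(\sigma^au)\neq0$. Given $g\in\OO_y$, choose $h\in H^a\otimes\Omega$ congruent to $g^Q$ modulo $\m_y^{NQ}$. Then $\varphi_Q(\sigma^auh)\in V_2\otimes\Omega$ is congruent to $\sigma_1g$ modulo $\m_y^{N-n}\OO_x$. So $\sigma_1$ has unbounded precision.

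Suppose $u$ has precision $N$, and let $g_0\in M$ and $g\in\OO_y$. Then $u^qg_0g^q$ lies in $V_{2q}\otimes\Omega+\m_y^N\OO_x$. Applying $\varphi$, we see that $u\varphi(g_0)$ has precision $\lfloor N/q\rfloor-n$. Hence $\sigma_1\varphi(g_0)^b$ restricts to an element of $V_2|_Z$ for every fixed $b$. This space has bounded dimension, so $\varphi(g_0)$ is constant on $Z$ and lies in $M$.
\end{proof}

Suppose now that $M\neq k$ is algebraically closed in $K$ and $\varphi(M)\subset M$. Then $K/M$ is separable (compare \cite{ejiri}). To see this, let $(b_l)$ be a basis of $M$ over $M^q$, with dual basis $(b_l^*)$ for the pairing $\varphi(bb')$. If $\sum a_l^qb_l=0$ with $a_l\in K$, then multiplying by $b_l^*$ and applying $\varphi$ gives $a_l=0$.

The valuation $v_G$ of a vertical prime divisor $G$ restricts to a divisorial valuation of $M$. Choose \'etale coordinates $y_1,\dots,y_d$ for this valuation, and write the splitting $\varphi|_M$ as $\eta_G\,(dy)^{1-q}$, where $dy=dy_1\wedge\dots\wedge dy_d$. Define the integral vertical divisor
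$$F=\sum_Gv_G(\eta_G)\,G.$$
The \emph{polar divisor} of a finite-dimensional space $H\subset M$ containing $1$ is the smallest $\Theta$ with $H\subset V(\Theta)$.

\begin{lem}\label{L:F}
Assume $\Delta\geq0$. Then $F\geq0$, and the following hold.
\begin{enumerate}
\item If $H$ separates $t$-jets, $t\geq1$, and $\delta=(q-1)(d+1)/t$, then $aF\leq a\delta\Theta+\dv g$ for some $a>0$ and $g\in M^\times$. In particular $D-\lambda F$ is $\Q$-effective whenever $0\leq(q-1)(d+1)\lambda<\eps_M(D)$.
\item If the smooth locus of $X$ contains a very free rational curve, then $F\neq0$.
\end{enumerate}
\end{lem}
\begin{proof}
The splitting preserves $\OO_G\cap M$, so $F\geq0$.

(1) Put $N=\binom{t+d}{d}$ and $a=Nt/(d+1)$. The bundle of $t$-jets on the smooth locus of a model of $M$ has rank $N$ and determinant $\omega^a$. Choose $N$ elements of $H$ whose jets are independent, and let $W(dy)^a$ be their determinant. Its $(q-1)$-st power, multiplied by $(\varphi|_M)^{\otimes a}$, is a function $g\in M^\times$. In the coordinates attached to $G$ we have $g=W^{q-1}\eta_G^a$ and $v_G(W)\geq-N\Theta_G$, where $\Theta_G$ is the coefficient of $G$. This is the asserted inequality. For the last statement, note that $\sigma H\subset V(jD)$ means $\sigma\in V(jD-\Theta)$.

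(2) If $F=0$, the form $\eta_G^{-1}(dy)^{q-1}$ pulls back to a section of $(\Omega_X^d)^{\otimes(q-1)}$ that is regular on the smooth locus. It is nonzero because $K/M$ is separable. But such a section vanishes on very free curves, and these cover a dense subset.
\end{proof}

\section{Extending sections from the fibers}\label{S:extend}

In this section $M\neq k,K$ is algebraically closed in $K$, we assume $\varphi(M)\subset M$, and we assume that $P$ is vertical. Put $K'=KM'$ and $F^+=P+\max(F,0)$.

Let $\Pi_Q:K\to K^QM$ be the orthogonal projection for the pairing $\varphi_Q(ab)$. It is $K^QM$-linear. For dual bases $(b_l)$, $(b_l^*)$ of $M$ over $M^Q$ it is given by
\begin{equation}\label{E:projection}
\Pi_Q(u)=\sum_l\varphi_Q(ub_l)^Qb_l^*.
\end{equation}
Extend $\Pi_q$ linearly over $M'$, and put $\psi(u)=\Pi_q(u)^{1/q}$. This is a splitting of the function field $K'/M'$ of the geometric generic fiber.

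\begin{lem}\label{L:relative}
\begin{enumerate}
\item For $u\in K$ we have $\psi_Q(u)^Q=\Pi_Q(u)$.
\item If $\Theta$ is the polar divisor of a subspace of $M$ and $b\in\Z$, then $\Pi_Q$ maps $V(QD-b\Theta)$ into $V(QD-b\Theta+QF^+)$.
\item If $\varphi$ is klt, so is $\psi$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Write $\Pi_q(u)=\sum a_l^qb_l$ with $a_l\in K$ and $b_l\in M$. Pairing with elements of $K^{qQ}M$ shows that $\Pi_{qQ}(u)=\sum\Pi_Q(a_l)^qb_l$. Now use induction.

(2) By $K^QM$-linearity it suffices to bound the pole of $\Pi_Q(u)$ along $G$ when $u\in\OO_G$. In \eqref{E:projection}, take for $(b_l)$ a basis of $\OO_G\cap M$ over its $Q$-th powers. Then $v_G(b_l^*)\geq-F_G(Q-1)/(q-1)$ and $v_G(\varphi_Q(ub_l))\geq-P_G$.

(3) Let $v$ be a divisorial valuation of $K'/M'$ that is invariant for $\psi$. It is given by a smooth divisor on a smooth model, and both are defined over some $M^{1/Q}$. So the residue field of $v$ on $KM^{1/Q}$ is separable over $M^{1/Q}$.

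Let $(b_l)$ be a basis of $M$ over $M^q$. We claim that $v(\sum a_lb_l^{1/q})=\min v(a_l)$ for $a_l\in K$. If not, we may assume that $a_1=1$, that all $v(a_l)\geq0$, and that the sum has positive value. Applying $\psi_Q$ gives a nontrivial relation among the $b_l^{1/qQ}$ over the residue field just mentioned. This contradicts separability.

If $u\in K$ and $\psi(u)=\sum a_lb_l^{1/q}$, then $\varphi(u)=\sum a_l\varphi(b_l)$. Hence $v(\varphi(u))\geq v(\psi(u))\geq v(u)/q$. So the divisorial valuation $v|_K$ is invariant for $\varphi$.
\end{proof}

Let $L_0\geq0$ have bounded fibers over $M$. Let $E_m$ be the space of $u\in K$ such that $\dv u+mL_0$ has nonnegative coefficient along every horizontal prime divisor.

\begin{prop}\label{P:extend}
Assume $\psi$ is klt. Let $L=L_0-R$, with $R\geq0$ vertical. Let $H\subset M$ contain $1$, separate $t$-jets, and have polar divisor $\Theta$. Suppose that
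$$V(jL-\Theta)\neq0\qquad\text{and}\qquad aF^+\leq a\delta\Theta+\dv g$$
for some $a>0$ and $g\in M^\times$, where $t/j$ and $1/j\delta$ are unbounded. Then:
\begin{enumerate}
\item $\eps(L)\geq1/2$;
\item there is a constant $C$ such that $\deg u\leq Cm$ for every fixed $m\geq0$ and every $u\in E_m$ of bounded degree.
\end{enumerate}
\end{prop}

When $\Delta\geq0$ and $\eps_M(L)$ is unbounded, such $H$, $j$ and $\delta$ exist by Lemma \ref{L:F}.

\begin{proof}
Choose $0\neq\sigma\in V(jL-\Theta)$. By \eqref{E:degree}, $\deg\sigma=O(j)$.

We first check that $\psi$ is bounded. We may assume that $\delta$ is rational and $b=aq\delta$ is an integer. For $u\in V(qmL_0)$, Lemma \ref{L:relative}(2) gives $\psi(u)^{aq}\sigma^b\in M\cdot V((aqm+bj)L_0)$. So $\deg\psi(u)=O(m+j\delta)$, as needed.

Identify $Z$ with its image under $U=M'V(L_0)$. There is a nonzero form $c\in U^{m_0}$, with $m_0$ fixed, such that $Z_c$ is smooth and $\psi$ has no zeros or poles on it. We take $c$ divisible by the linear form $1\in U$.

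\emph{A filtration.} Consider the graded domain $S=\bigoplus_mM'E_m$. By \eqref{E:projection}, $\psi(S_{qm})\subset S_m$. Any finite set of vertical prime divisors lies in $\dv h+b\Theta$ for some $b$ and $0\neq h\in H^b$. So each $u\in E_m$ lies in $M\cdot V(mL-b\Theta)$ for some $b\in\Z$. For $0\neq u\in S_m$ we may therefore define the real number
$$\mu(u)=\lim_{Q\to\infty}\frac1Q\max\{b\in\Z:u^Q\in M\cdot V(QmL-b\Theta)\}.$$
Call a function $\gamma\geq\mu$ on the homogeneous elements of $S$, with values in $\R\cup\{\infty\}$, \emph{admissible} if
\begin{gather*}
\gamma(uu')\geq\gamma(u)+\gamma(u'),\qquad\gamma(u+u')\geq\min(\gamma(u),\gamma(u')),\\
\gamma(u^b)=b\gamma(u),\qquad\gamma(\psi(u))\geq\gamma(u)/q-\delta
\end{gather*}
whenever these make sense. The function $\mu$ itself is admissible. For the last condition, use $\psi(u)^{qQ}=\Pi_{qQ}(u^Q)$ and Lemma \ref{L:relative}(2).

\emph{From the filtration to a valuation.} Let $s\in S_m$ be a nonzero multiple of $c$. We adapt Berkovich's proof that spectra are nonempty \cite[Theorem 1.2.1]{berkovich}. By Zorn's lemma there is a maximal admissible $\gamma$ with $\gamma(s)=\mu(s)$. If $\gamma(s')<\infty$, then
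$$\gamma^{s'}(u)=\lim_{b\to\infty}\big(\gamma(us'^b)-b\gamma(s')\big)$$
is admissible and at least $\gamma$. Maximality gives $\gamma^s=\gamma$, so $\gamma(us)=\gamma(u)+\gamma(s)$ for all $u$. Then $\gamma^{s'}(s)=\gamma(s)$, and maximality gives $\gamma^{s'}=\gamma$. Thus $\gamma$ is additive on products.

The elements with $\gamma=\infty$ define a prime ideal $\mathfrak p$ of $\OO(Z_c)$ with $\psi(\mathfrak p)\subset\mathfrak p$. The pairing is perfect on $Z_c$, so \eqref{E:gram} gives $\mathfrak p\subset\mathfrak p^{[q]}$, and $\mathfrak p=0$. Since $U$ generates $K'$, it follows that $\gamma$ is finite on all nonzero homogeneous elements. Let $\gamma_1$ be its value on $1\in S_1$. Then $\gamma(u)=m'\gamma_1+v(u)$ for $u\in S_{m'}$, where $v$ is a real valuation of $K'/M'$ with $v(\psi(u))\geq v(u)/q-\delta$.

Proposition \ref{P:izumi} applies to $v$. From $\gamma(\sigma)\geq\mu(\sigma)\geq1$ we get $j\gamma_1\geq1-O(j\delta)$. Since $j\delta\to0$, we conclude that
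\begin{equation}\label{E:slope}
\mu(s)\geq m/2j\quad\text{if $s\in S_m$ is a multiple of $c$ and $\deg s$ is bounded.}
\end{equation}

\emph{Proof of (2).} Apply \eqref{E:slope} to $cu^N$ with $N$ fixed. For large $Q$ we get $(cu^N)^Q\in M\cdot V(Q(Nm+m_0)L_0)$. By \eqref{E:degree}, $N\deg u\leq C'(Nm+2m_0)$. Now let $N$ grow.

\emph{Proof of (1).} Put $m=2m_0$ and $W=cU^{m_0}\subset S_m$. This space separates $m_0$-jets on $Z$. Apply \eqref{E:slope} to a basis of $W$. For large $e$ and $b=\lfloor em/4j\rfloor$ we obtain $W^e\subset M'V(emL-b\Theta)$. So $V(emL-b\Theta)$ separates $em_0$-jets on the fiber. Since $t/j$ is unbounded, $H^b$ separates $em_0$-jets on the base. The fibration is smooth at $x$, so the product of these two spaces separates $em_0$-jets on $X$. It lies in $V(emL)$, whence $\eps(L)\geq1/2$.
\end{proof}

\section{Divisors of bounded width}\label{S:bounded}

Write $\PsAut(X,\Delta)$ for the group of birational self-maps of $X$ that are isomorphisms in codimension one and preserve $\Delta$. The next result is a characteristic $p$ relative of the finiteness theorem in \cite{serebrennikov}.

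\begin{prop}\label{P:bounded}
Let $(X,\Delta)$ be a Frobenius split klt Calabi--Yau pair with $\Cl(X)$ finitely generated. Suppose $1/\eps(L)$ and $w(L)$ are bounded. Then there are a fixed integer $a>0$, a fixed reduced divisor $B$, and $g\in\PsAut(X,\Delta)$ such that $a\,g^*L$ is linearly equivalent to an effective divisor with support $B$.
\end{prop}
\begin{proof}
\emph{Step 1: spreading out.} Choose a subfield $M\subset k$, finitely generated over $\overline\F_p$, over which $X$, the $k$-linear map $u\mapsto\varphi(u)^q$, and generators of $\Cl(X)$ are defined. By \cite{dejong} we may assume that $M$ is the function field of a smooth projective variety $Y$ over $\overline\F_p$. Let $\mathscr X\to Y$ be a normal projective model of $X$, with function field $K_0$.

The map $u\mapsto\varphi(u)^q$ descends to a projection $\Pi:K_0\to K_0^qM$. Choose a splitting $\varphi_M$ of $M$. If $\Pi(u)=\sum a_l^qb_l$ with $b_l\in M$, put $\varphi_0(u)=\sum a_l\varphi_M(b_l)$. Then $(\mathscr X,\varphi_0,M)$ is as in section \ref{S:extend}, unless $Y$ is a point. The divisor $P$ is vertical because $\Delta\geq0$. The splitting $\psi$ becomes $\varphi$ over $k$, so it is klt.

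We may assume that $L$ is prepared and defined over $M$. We claim that it extends to a divisor $\mathscr L$ on $\mathscr X$ such that $w(\mathscr L)$ is bounded and $\eps(\mathscr L-2A)\geq1/2$. Here $A$ is the pullback of a fixed effective very ample divisor on $Y$, so large that $F^+\leq A+\dv g$ for some $g\in M^\times$. If $Y$ is a point, we take $A=0$ and there is nothing to prove.

\emph{Step 2: proof of the claim.} There is a fixed $N$ such that $\eps(\mathscr L)\geq1/2$ for every extension with $\mathscr L-NA$ big. Otherwise we could choose counterexamples with $N$ unbounded. Take $j$ with $V(j(\mathscr L-NA))\neq0$, and put $\Theta=jNA$, $t=jN$ and $\delta=1/jN$. For $L_0$ take $\mathscr L$ plus a large vertical divisor; it has bounded fibers because $\dim V(mL)\leq(mw(L)+1)^n$. Proposition \ref{P:extend}(1) now gives a contradiction.

Among the extensions with $\mathscr L-(N+2)A$ big, choose one of least degree with respect to a fixed polarization of $\mathscr X$. Then $\eps(\mathscr L-2A)\geq1/2$, so Lemma \ref{L:prepare} applies to both $\mathscr L$ and $\mathscr L-A$.

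Suppose $w(\mathscr L)$ is unbounded, and apply Proposition \ref{P:fibration} to a prepared multiple. Since $w(L)$ is bounded, part (1) shows that the resulting field lies in $M$. By part (3), there is an effective vertical $\Q$-divisor $\Theta$ of unbounded degree with $\mathscr L-\Theta$ $\Q$-effective.

Over $\overline\F_p$, the vertical divisors modulo $\Q$-linear equivalence form a finitely generated group, and each is dominated by a multiple of $A$. So we may round $\Theta/2$ to an integral vertical divisor $\Theta'$ of unbounded degree such that $\Theta/2-\Theta'+N'A$ is $\Q$-effective, with $N'$ fixed. Then $\mathscr L-\Theta'+N'A$ is big. The extension $\mathscr L-\Theta'+(N'+N+2)A$ has smaller degree than $\mathscr L$, a contradiction.

\emph{Step 3: counting over a finite field.} Without changing the class of $L$ or the $\Q$-linear class of $\mathscr L$, we may assume that $\mathscr L$ lies in a fixed finitely generated group of divisors. All our data are then defined over one fixed finite field. Replace $\mathscr L$ by a prepared bounded multiple. For a bounded $m$, the space $V=V(m\mathscr L)$ contains the following elements, all defined over that field:
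\begin{itemize}
\item $1$, a basis $(u_\alpha)$ of $K_0$ over $K_0^q$, and the $\varphi_0(u_\alpha)$;
\item $\sigma,\sigma b_1,\dots,\sigma b_l$, where $\sigma\neq0$ and the $b$'s are fixed affine coordinates on $Y$;
\item $c\sigma$, with $c$ as in Lemma \ref{L:prepare}.
\end{itemize}
Since $w(\mathscr L)$ is bounded, $V$ has bounded dimension and maps $\mathscr X$ birationally onto a variety of bounded degree. Over a finite field there are finitely many such varieties with marked linear forms. So for almost all $i$ these data are isomorphic to one another.

The resulting automorphisms of $K_0$ fix $M$ and commute with $\varphi_0$. They therefore extend to automorphisms of $K/k$ commuting with $\varphi$. They identify the rings
$$\mathscr R=k[V][1/c\sigma]=\OO(X\setminus B_i),$$
where $B_i$ is the support on $X$ of $\dv(c\sigma)+(m+1)\mathscr L$.

Consider the divisorial valuations with $\varphi(\OO_v)\subset\OO_v$. These are the prime divisors of $X$ together with the finite set $\mathscr E$ of Corollary \ref{C:finite}. Only finitely many of them fail to come from a height one prime of $\mathscr R$, and our automorphisms identify these finite sets. The ring $\mathscr R$ is the Krull domain defined by the prime divisors outside $B_i$. So the finite set contains $\mathscr E$ and the components of $B_i$.

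By the pigeonhole principle, we may assume that the identifications respect these two subsets. They then permute the prime divisors of $X$ and commute with $\varphi$, so they lie in $\PsAut(X,\Delta)$. They carry all the $B_i$ to one fixed $B$.
\end{proof}

\section{The main theorem}\label{S:main}

Let $(X,\Delta)$ be a Frobenius split $\Q$-factorial klt Calabi--Yau pair of dimension $n$ over an algebraically closed field $k$ of characteristic $p>0$. Assume that the smooth locus of $X$ contains a very free rational curve. For smooth $X$ this says that $X$ is separably rationally connected. The Albanese variety of $X$ is trivial, so $\Cl(X)$ is finitely generated by the theorem of the base, and $\Cl(X)\otimes\R=N^1(X)_\R$. Let $\Gamma$ be the image of $\PsAut(X,\Delta)$ in $\mathrm{GL}(N^1(X)_\R)$.

\begin{prop}\label{P:seshadri}
There is $\eps_0>0$ such that $\eps(D)\geq\eps_0$ for every big integral divisor $D$ on $X$.
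\end{prop}
\begin{proof}
Suppose $\eps(D)\to0$. By Lemma \ref{L:prepare}, there is a prepared divisor $L\sim\nu D$ with $\nu$ unbounded and $\eps(L)$ bounded. If $w(L)$ is bounded, put $M=k$. Otherwise let $M$ be given by Proposition \ref{P:fibration}; then $M\neq K$, because $\eps(L)$ is bounded. In both cases the conclusion of Proposition \ref{P:extend}(2) holds for $L_0=L$. When $M=k$ it is just \eqref{E:degree}.

\emph{Step 1: there is $L'=aL-R$, with $a$ fixed and $R\geq0$ vertical, such that $1/\eps(L')$ and $w(L')$ are bounded.} We may assume $M\neq k$. Then $F\neq0$ by Lemma \ref{L:F}. Let $b$ be the largest integer such that $L_1=L-bF$ has $\eps(L_1)\geq1/4$.

If $\eps_M(L_1)$ were unbounded, then $\eps(L_1)\geq1/2$ by Proposition \ref{P:extend}(1), and $L_1-2F$ would be $\Q$-effective by Lemma \ref{L:F}. This would give $\eps(L_1-F)\geq1/4$, contrary to the choice of $b$. So $\eps_M(L_1)$ is bounded.

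If $w(L_1)$ is bounded we are done. Otherwise apply Proposition \ref{P:fibration} to a prepared multiple of $L_1$, obtaining a field $M_1$. Since $L_1\leq L$, part (1) gives $M_1\subset M$. Part (3) gives $M_1\neq M$. Divisors vertical for $M_1$ are vertical for $M$, so we may repeat the argument. It stops after at most $n$ rounds.

Now apply Proposition \ref{P:bounded} to $L'$. After moving everything by $g$ and enlarging $a$, we find $s\in V(L')\subset V(aL)$ with
$$\dv s+L'=D_0+N.$$
Here $D_0$ is a fixed effective big divisor, and $N\geq0$ has fixed, possibly empty, support and unbounded coefficients. Since $sV(D_0)\subset V(aL)$, and similarly for multiples, every fixed element of $K$ has bounded degree on the fiber.

\emph{Step 2: the field $M$ is fixed.} Again we may assume $M\neq k$. Regard the generic fiber as a geometrically integral subscheme $Z\subset X\otimes_kM$. By the last remark, it has bounded degree in a fixed projective embedding of $X$.

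Let $y_1,\dots,y_d$ be a separating transcendence basis of $M$. The derivations $\partial/\partial y_l$ give elements $\xi_l\in\Hom(I_Z,\OO_Z)$. Any element $\xi$ of this group equals $\sum u_l\xi_l$, where $u_l=\xi(1\otimes y_l-y_l\otimes1)\in K$. The local ring of a horizontal prime divisor contains $M$, so $u_l\in E_0$. At its generic point, $Z$ is cut out by forms of bounded degree $e$, and both $\xi$ and the $\xi_l$ take these forms to sections of $\OO_Z(e)$. By Cramer's rule the $u_l$ have bounded degree. Proposition \ref{P:extend}(2) now gives $\deg u_l=0$, so $u_l\in M$.

Thus the Hilbert scheme of $X$ has a tangent space of dimension $d$ at $Z$. The $d$-dimensional family of fibers is therefore dense in one of its components. Integral subschemes of bounded degree lie in finitely many components, and the component determines $M$.

\emph{Step 3: the contradiction.} Consider the quotient of $\Cl(X)$ by the vertical divisors and the components of $N$. It is a fixed finitely generated group. The fixed class of $D_0$ in it is divisible by the unbounded integer $\nu$, so it is torsion. Since $D_0$ is big, there is a fixed $u\in K\setminus M$ whose horizontal poles lie in the support of $N$.

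The coefficients of $N$ are unbounded, so $su^b\in E_a$ for every fixed $b$. These functions have bounded degree, and $\deg(su^b)\geq b-\deg s$. For large $b$ this contradicts Proposition \ref{P:extend}(2).
\end{proof}

We recall what we need from Looijenga \cite[\S\S4--5]{looijenga}. Let $\mathscr C$ be an open convex cone whose closure contains no line, and let $\Gamma$ be a linear group preserving $\mathscr C$ and a lattice $\Lambda$. Let $\mathscr C_+$ be the convex hull of the rational points of $\overline{\mathscr C}$. Then the following are equivalent:
\begin{itemize}
\item the extreme points of the convex hull of $\mathscr C\cap\Lambda$ form finitely many orbits;
\item the translates of some rational polyhedral cone in $\mathscr C_+$ cover $\mathscr C$.
\end{itemize}
When these hold, $\Gamma$ is finitely presented and has a rational polyhedral fundamental domain on $\mathscr C_+$. Moreover, every face of $\mathscr C_+$ is cut out by a rational linear form nonnegative on $\mathscr C$, and is the union of the translates of a rational polyhedral cone under its stabilizer.

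We also use the characteristic function $\chi_{\mathscr C}(y)=\int_{\mathscr C^\vee}e^{-\xi(y)}d\xi$. It is $\Gamma$-invariant and homogeneous of degree $-\dim\mathscr C$. It strictly decreases in the directions of $\overline{\mathscr C}\setminus\{0\}$, and it tends to infinity at the boundary.

\begin{thm}\label{T:main}
Let $(X,\Delta)$ be as above.
\begin{enumerate}
\item The cone $\Eff(X)$ is the convex hull of the rational pseudoeffective classes.
\item The action of $\PsAut(X,\Delta)$ on $\Eff(X)$ has a rational polyhedral fundamental domain.
\item The group $\Gamma$ is finitely presented.
\item The ample Cartier classes of any given degree form finitely many orbits under $\Aut(X,\Delta)$.
\item Up to $\PsAut(X,\Delta)$ and birational equivalence of the base, there are finitely many fibrations $X\to Y$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\mathscr C$ be the big cone, and let $\Lambda$ be the image of $\Cl(X)$. We first show that the minimal big divisors form finitely many orbits. Take any sequence $D$ of them. By Proposition \ref{P:seshadri}, a fixed multiple of $D$ is equivalent to a prepared divisor.

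Suppose $w(D)$ is unbounded. Then Proposition \ref{P:fibration} and Lemma \ref{L:F} give a nonzero effective integral divisor $F$ with $D-2F$ $\Q$-effective. So $D-F$ is big, contradicting minimality. Hence $w(D)$ is bounded. By Proposition \ref{P:bounded}, $a\,g^*D$ is equivalent to an effective divisor with fixed support $B$. Its coefficients are at most $a$, since otherwise $g^*D$ minus a component of $B$ would be big. So the class of $g^*D$ is fixed, which proves finiteness.

If $G$ is a prime divisor and $D-G$ is big, then $D$ is the midpoint of the big classes $D\pm G$. So every extreme point of the convex hull of $\mathscr C\cap\Lambda$ is minimal. Looijenga's results now give (3), and a rational polyhedral fundamental domain $\Sigma$ on $\mathscr C_+$. Thus (2) will follow from (1).

For (1), we show by induction on dimension that every face $\mathscr F$ of $\mathscr C_+$ consists of effective classes. Big classes are effective, so assume $\mathscr F\neq0,\mathscr C_+$. Put $\mathscr F^e=\mathscr F\cap\Eff(X)$. By induction it contains every proper face of $\mathscr F$. Choose a rational polyhedral cone whose translates under the stabilizer cover $\mathscr F$, and let $y_l$ be those of its generators that are interior to $\mathscr F$. Every point of $\mathscr F$ is then a translate of
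\begin{equation}\label{E:face}
\textstyle\sum a_ly_l+f,\qquad a_l\geq0,\quad f\in\mathscr F^e.
\end{equation}

\emph{First, $\mathscr F^e\neq0$.} Let $\xi$ be an integral form cutting out $\mathscr F$, and let $D\in\mathscr C\cap\Lambda$ minimize $\xi$. Choose $0\neq f\in\mathscr F\cap\Lambda$. If $\mathscr F^e=0$, then $\xi$ is positive on every prime divisor. So all the classes $D+bf$ with $b\geq0$ are minimal, and two of them lie in the same orbit. This is impossible, because $\chi_{\mathscr C}(D+bf)$ is strictly decreasing in $b$.

\emph{Second, $\mathscr F^e$ meets the interior of $\mathscr F$.} Otherwise it is a proper face. Let $h(y)$ be the minimum of $\xi(y)$ over the nonzero integral forms $\xi$ on the span of $\mathscr F$ that are nonnegative on $\mathscr F$ and vanish on $\mathscr F^e$. The function $h^{\dim\mathscr F}\chi_{\mathscr F}$ is invariant under the stabilizer, and \eqref{E:face} shows that it is bounded on the interior. Now move an interior point towards the boundary in the direction $-f$, where $0\neq f\in\mathscr F^e$. Then $h$ stays constant and positive while $\chi_{\mathscr F}\to\infty$, a contradiction.

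\emph{Third, $\mathscr F^e$ is dense in $\mathscr F$.} Fix an interior point $y_0\in\mathscr F^e$, and let $z$ span an extremal ray of $\overline{\mathscr F}$. For $\eta>0$ write $z+\eta y_0=g(y+f)$, with $y=\sum a_ly_l$ and $f$ as in \eqref{E:face}. In the order defined by $\overline{\mathscr F}$ we have $by_0\leq y\leq Cby_0$ for some $b\geq0$, with $C$ independent of $\eta$. Along a sequence $\eta\to0$, the classes $gf$, $b\,gy_0$ and $gy$ converge to multiples of $z$. One of the first two limits is nonzero, so $z\in\overline{\mathscr F^e}$.

Being convex and dense, $\mathscr F^e$ contains the interior of $\mathscr F$. This completes the induction and proves (1) and (2).

Let $G_1,\dots,G_s$ be nonzero effective Cartier divisors generating $\Sigma$. An ample Cartier class can be written $H=\sum x_l\,gG_l$ with $x_l\geq0$ and $g\in\Gamma$. Then $H^n\geq\sum x_l$, so $g^{-1}H$ lies in a finite set once $H^n$ is given. A pseudo-automorphism taking an ample class to an ample class is an automorphism, and (4) follows.

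For (5), attach to a fibration the smallest face of $\Eff(X)$ containing the pullback of an ample class. The ratios of sections of the divisors on this face generate the function field of the base. By (2) there are finitely many orbits of faces.
\end{proof}

To pass to the nef cone we need only the expected bound on the length of extremal rays:
\begin{itemize}
\item[$(*)$] If $G\geq0$ is a $\Q$-divisor and $(X,\Delta+G)$ is klt, then every $G$-negative extremal ray of $\overline{\mathrm{NE}}(X)$ contains a curve $C$ with $G\cdot C\geq-2n$.
\end{itemize}
For $n=3$ and $p>5$ this is part of the cone theorem of Birkar and Waldron \cite[Theorem 1.1]{BW}.

\begin{cor}\label{C:nef}
Suppose that $n=3$ and $p>5$, or more generally that $(*)$ holds. Then $\Aut(X,\Delta)$ acts on $\Nef(X)\cap\Eff(X)$ with a rational polyhedral fundamental domain, and its image in $\Gamma$ is finitely presented.
\end{cor}
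\begin{proof}
There is a rational $\eta>0$ such that each $(X,\Delta+\eta G_l)$ is klt. This follows from Proposition \ref{P:izumi}, since a divisorial valuation satisfies its hypothesis with $\delta$ equal to the log discrepancy. The same $\eta$ works for the transforms $gG_l$.

Fix $g$. On each extremal ray that is negative on some $gG_l$, choose a curve $C$ of least degree. By $(*)$, the integer vector $(gG_l\cdot C)_l$ has entries at least $-b$, where $b=\lceil2n/\eta\rceil$. Let $J_g\subset(\Z_{\geq-b})^s$ be the upward closed set generated by these vectors. For $x_l\geq0$, the class $\sum x_l\,gG_l$ is nef exactly when $x$ pairs nonnegatively with $J_g$. By Dickson's lemma $J_g$ has finitely many minimal elements, so $g\Sigma\cap\Nef(X)$ is rational polyhedral. Together with Theorem \ref{T:main}, this shows that $\Nef(X)\cap\Eff(X)$ is the convex hull of the rational nef classes.

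By Maclagan's theorem \cite{maclagan}, in any infinite family of monomial ideals one member contains another. So among any infinitely many $g$ for which $g\Sigma$ meets the ample cone, there are two with $J_{g'}\subset J_g$. Then $g'g^{-1}$ takes an ample class to a nef class. It therefore takes some ample class to an ample class, and comes from an automorphism. Hence these $g$ lie in finitely many cosets of the image of $\Aut(X,\Delta)$. The corresponding cones $g\Sigma\cap\Nef(X)$ generate a rational polyhedral cone whose translates under $\Aut(X,\Delta)$ cover the ample cone. Now apply Looijenga's results once more.
\end{proof}

\begin{remark}
Examples with $\Gamma$ infinite exist in every dimension $n\geq2$ and every characteristic. Let $X\subset(\PP^1)^{n+1}$ be a general hypersurface of multidegree $(1,2,\dots,2)$. It is smooth and rational, and $|-K_X|$ is a pencil whose general member is Frobenius split. For $q>2$, a general section of $\omega_X^{1-q}$, suitably scaled, is a splitting. Its boundary is a sum of $q-1$ smooth fibers with coefficient $1/(q-1)$, so the pair is klt.
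\end{remark}

\begin{remark}
Proposition \ref{P:seshadri} and Lemma \ref{L:prepare} give an integer $m$ such that $|mD|$ is birational for every big integral divisor $D$ on $X$. Unlike Birkar's constant in characteristic $0$, this $m$ is only shown to exist for each pair separately.
\end{remark}

The argument leaves several parts of the conjecture untouched. We have not proved $(*)$ in dimension greater than three, and we have not treated the movable cone. Frobenius splitting is used to make the fibrations separable and the divisor $F$ effective. Rational connectedness is used only to make $F$ nonzero and $\Cl(X)$ finitely generated. When $\Delta=0$ and $K_X$ is trivial, $F$ can vanish, and a different idea is needed.

\end{document}
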